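\documentclass[12pt]{amsart}

\usepackage{amssymb}
\usepackage{amsthm}
\usepackage{amsmath}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\id}{\operatorname{id}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{maintheorem}{Theorem}
\renewcommand*{\themaintheorem}{\Alph{maintheorem}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\renewcommand{\labelenumi}{(\alph{enumi})}

\title[Cones without expanding Ricci solitons]{Cones without expanding Ricci solitons \\ in dimension four and higher}
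\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Ricci solitons, conical singularities, scalar curvature, cobordism}

\begin{document}

\begin{abstract}
We exhibit four-dimensional cones of positive scalar curvature, with link $\RP^2 \times S^1$, which are not asymptotic cones of gradient expanding Ricci solitons of any topology, even if isolated orbifold singularities are allowed. This answers a question of Bamler-Chen in the negative. If the projective plane is small enough, then no Ricci flow at all comes out of the cone. Such cones exist in all dimensions $n \geq 4$, with simply connected links for $n \geq 7$. The obstruction is a general one: a map on the link whose energy density is dominated by the scalar curvature extends over every expanding soliton asymptotic to the cone, with image close to the original image.
\end{abstract}

\maketitle

\section*{Introduction}

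From dimension four on, a Ricci flow can develop singularities that are modelled on cones \cite{FIK03, Max14}. The standard proposal for continuing such a flow is to glue in an expanding Ricci soliton with the same asymptotic cone, see \cite{FIK03, GS18, AK22} and, for a recent application in dimension four, \cite{KO26}. It is therefore important to know whether this soliton exists.

The cones that arise from singularities have nonnegative scalar curvature. Accordingly, Bamler-Chen \cite[Question 1.1]{BC23} raised the following problem: is every four-dimensional cone of nonnegative scalar curvature the asymptotic cone of a gradient expanding Ricci soliton of nonnegative scalar curvature? They allow the soliton to have isolated orbifold singularities, and they prove existence whenever the link is diffeomorphic to a spherical space form. Nienhaus-Wink \cite{NW23} proved existence for the cones over all products of round spheres $S^2 \times S^1$.

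We show that the answer is negative in general. Counterexamples are already found among the $\Z_2$-quotients of the cones of Nienhaus-Wink.

\begin{maintheorem}
\label{MainTheorem}
Let $\gamma_{a,b}$ be the cone over $\RP^2(a) \times S^1(b)$, where the factors are round with radii $a$ and $b$.
\begin{enumerate}
    \item If $a^{-2} > 3 + 2b^{-2}$, then $\gamma_{a,b}$ has positive scalar curvature and is not the asymptotic cone of any gradient expanding Ricci soliton, on a manifold or on an orbifold with isolated singularities.
    \item There is $\varepsilon>0$ such that for $a < \varepsilon \min \{ 1, b \}$ no Ricci flow comes out of $\gamma_{a,b}$, or out of any conical singularity modelled on $\gamma_{a,b}$.
    \item Let $N$ be one of the manifolds
    \begin{align*}
        \RP^2 \times S^{n-3} \ \ (n \geq 4), \qquad \CP^2 \times S^{n-5} \ \ (n \geq 6), \qquad (\RP^2 \times S^1) \# N',
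    \end{align*}
    where $N'$ is any closed $3$-manifold of positive scalar curvature. There is a nonempty $C^2$-open set of metrics on $N$ whose cones satisfy the conclusions of (a) and (b).
\end{enumerate}
\end{maintheorem}

All Ricci flows in this paper are complete and have bounded curvature on compact time intervals. Part (b) assumes nothing further about the topology or the curvature of the flow near the vertex, see definition \ref{DefFlowOutOfCone}.

The obstruction depends on the metric of the link and not only on its topology. Every link in Theorem \ref{MainTheorem} bounds a compact manifold, and $\R^2 \times \RP^2$ does carry asymptotically conical expanders \cite{BDGW15, NW23}. Moreover, dividing the solitons of \cite{NW23} by the antipodal map gives an expander on $(\R^3/\pm 1) \times S^1$ for every $\gamma_{a,b}$. Its singular set is a circle, and part (a) shows that isolated singularities would not suffice.

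The four-dimensional links in Theorem \ref{MainTheorem} are not orientable. Such links are included in the setting of \cite{BC23}. However, Bamler-Chen also conjecture existence for all orientable cones of nonnegative scalar curvature, and we neither prove nor disprove that conjecture. \vspace{2mm}

Theorem \ref{MainTheorem} (a) follows from a restriction on the topology of expanders which applies to every link. Recall that the cone $dr^2 + r^2 h$ over $(N^{n-1},h)$ has scalar curvature $r^{-2} \left( R_h - (n-1)(n-2) \right)$. If $M$ is asymptotic to this cone, let $\overline{M} = M \cup N$ be the compactification with boundary $N$ at $r = \infty$.

\begin{maintheorem}
\label{ExtensionTheorem}
Let $M^n$, $n \geq 3$, be a gradient expanding Ricci soliton asymptotic to the cone over $(N,h)$, possibly with isolated orbifold singularities. Suppose that $\varphi \colon N \to \R^k$ is smooth and
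\begin{align*}
    |d\varphi|_h^2 < R_h - (n-1)(n-2).
\end{align*}
Then $\varphi$ has a continuous extension $\Phi \colon \overline{M} \to \R^k$ with $\dist(\Phi, \varphi(N)) < \sqrt{n}$.
\end{maintheorem}

The constant $\sqrt{n}$ cannot be lowered below $\sqrt{n-2}$, see remark \ref{Sharpness}. Theorem \ref{ExtensionTheorem} also restricts the expanders of orientable cones. For example, if $a^{-2} > 3+2b^{-2}$, then every expander asymptotic to the cone over $S^2(a) \times S^1(b)$ has positive first Betti number. In every dimension, it shows that the Ricci flat factors in \cite[Theorem A (c)]{NW23} cannot be replaced by positive Einstein manifolds, even if the soliton is allowed to break the symmetry. See corollary \ref{OrientableConsequences} for both statements.

Theorem \ref{MainTheorem} (b) follows from a local criterion for the formation of singularities. It says that a long neck of positive scalar curvature must pinch if its cross section is not a boundary.

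\begin{maintheorem}
\label{NeckTheorem}
Let $(M^n,g)$ be complete and let $z \colon M \to S^k$, $k \geq 2$, be a smooth map which equals the south pole outside a compact set and whose regular fibers are not null-cobordant. Suppose that for some $\lambda>0$ we have
\begin{align*}
    R \geq \lambda \ \text{ on the preimage of the upper hemisphere} \quad \text{and} \quad |dz|^2 \leq \frac{\lambda}{200n} \ \text{ on } M.
\end{align*}
Then no Ricci flow with initial metric $g$ exists on the time interval $[0, 2n/\lambda]$.
\end{maintheorem}

Existence of expanders is known for cones with nonnegative curvature operator by Schulze-Simon \cite{SS13} and Deruelle \cite{Der16}, and for many symmetric cones, see \cite{GK04, DW09, BDGW15, AK22, NW23}. Recent work also addresses the possibility that one cone has several continuations \cite{BCC26, DOS26}. The non-existence results in this literature concern restricted classes of solitons. Conlon-Deruelle-Sun \cite{CDS19} determine which K\"ahler cones have smooth K\"ahler expanders, Bamler-Chen \cite{BC23} show that the expander degree of an exotic $4$-disk vanishes, and Rajan \cite{Raj25} develops a degree theory for the cohomogeneity one solitons with link $S^2 \times S^1$. For Poincar\'e-Einstein metrics, Gursky-Han \cite{GH17} obtained non-existence on a fixed manifold by index theory.

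The closest precedents for Theorem \ref{ExtensionTheorem} are the connectedness theorems of Witten-Yau \cite{WY99} for Poincar\'e-Einstein manifolds and of Munteanu-Wang \cite{MW12} for expanders. For cones of positive scalar curvature, connectedness at infinity is the special case in which $\varphi$ is locally constant. The idea of comparing scalar curvature with the dilation of maps goes back to Gromov-Lawson \cite{GL80a}. In dimension three, Bray-Brendle-Eichmair-Neves \cite{BBEN10} controlled projective planes under Ricci flow by means of minimal surfaces. Our arguments use only the heat equation. \vspace{2mm}

\textit{Strategy of the proof and structure of the paper.} Let a map $u$ evolve by the heat equation along a Ricci flow. Its value at a later point is the mean of $u$ with respect to a probability measure. By the Poincar\'e inequality of Hein-Naber \cite{HN14}, the variance after time $t$ is at most $2t$ times the mean of $|du|^2$. On the other hand, the mean of the scalar curvature is at most $\frac{n}{2t}$, see Bamler \cite{Bam20}. Our main observation is that the two factors of $t$ cancel. If $|du|^2 \leq R$ initially, then the variance is at most $n$ for all time, so the evolved map stays close to the image of $u$. Section \ref{SectionHeat} recalls these estimates.

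On an expander, the inequality $|du|^2 \leq R$ is only available near infinity. In section \ref{SectionExpanders} we show that the influence of a compact set decays like $t^{-n/2}$, which is fast enough to ignore it. This gives Theorem \ref{ExtensionTheorem} in section \ref{SectionExtension}. In section \ref{SectionNecks} we localize the argument with barriers built from solutions of the heat equation and prove Theorem \ref{NeckTheorem}.

Section \ref{SectionProofMainTheorem} deduces Theorem \ref{MainTheorem}. If there were an expander for $\gamma_{a,b}$, then the projection $\RP^2 \times S^1 \to S^1$ would extend over it, and a regular fiber would be a compact $3$-manifold with boundary $\RP^2$.

\section{The heat equation along a Ricci flow}
\label{SectionHeat}

Throughout the paper, $M$ is a connected manifold of dimension $n \geq 3$, or a connected orbifold with finitely many singular points. On an orbifold, functions are smooth in orbifold charts, so the maximum principle applies at the singular points too. For $u \colon M \to \R^k$ we write $|du|^2 = \sum_i |\nabla u_i|^2$. Cobordism means unoriented cobordism.

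Let $g(t)$ be a Ricci flow on $M$ and set $\square = \partial_t - \Delta_{g(t)}$. Recall that
\begin{align}
\label{ScalEvolution}
    \square R = 2 |\Ric|^2 \geq \frac{2}{n} R^2.
\end{align}
For $s \leq t$ and bounded continuous $u$, let $P_{s,t}u$ be the value at time $t$ of the bounded solution of $\square w = 0$ with $w(\cdot,s)=u$. For each $x \in M$ there is a probability measure $\nu$ on $M$, the conjugate heat kernel measure, such that $P_{s,t}u(x) = \int u \, d\nu$.

The following estimates are known, see \cite{HN14} for (b) and \cite[Section 5]{Bam20} for (c). We include the proofs, which apply equally to orbifolds.

\begin{proposition}
\label{HeatEstimates}
Let $s<t$ and let $u \colon M \to \R^k$ be smooth with $u$ and $du$ bounded. Then
\begin{enumerate}
    \item $|d P_{s,t}u|^2_{g(t)} \leq P_{s,t} \big( |du|^2_{g(s)} \big),$
    \item $P_{s,t}\big(|u|^2\big) - |P_{s,t}u|^2 \leq 2(t-s) P_{s,t} \big( |du|^2_{g(s)} \big),$
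    \item $P_{s,t} \big( R_{g(s)} \big) \leq \frac{n}{2(t-s)}.$
\end{enumerate}
\end{proposition}
\begin{proof}
Let $w = P_{s,t}u$ and $e = P_{s,t}(|du|^2_{g(s)})$, regarded as functions of $(x,t)$. Along a Ricci flow the Bochner formula reads $\square |dw|^2 = -2|\nabla dw|^2$. Since $dw$ is bounded by Bernstein's estimate, the maximum principle gives (a).

The left hand side $V$ of (b) vanishes at time $s$, and by (a)
\begin{align*}
    \square V = 2|dw|^2 \leq 2e = \square \big( 2(t-s) e \big).
\end{align*}
This proves (b).

For (c), fix $(x,t)$ and set $y(\tau) = P_{\tau,t}(R_{g(\tau)})(x)$ for $\tau \in [s,t]$. By \eqref{ScalEvolution} and Jensen's inequality, $y' \geq \frac{2}{n} y^2$. If $y(s)>0$, then $y$ remains positive and
\begin{align*}
    0 < \frac{1}{y(t)} \leq \frac{1}{y(s)} - \frac{2}{n}(t-s),
\end{align*}
as required.
\end{proof}

We also need the standard fact that decay at infinity is preserved.

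\begin{lemma}
\label{DecayAtInfinity}
Let $w$ be a bounded smooth function on $M \times [s,t]$. If $w(\cdot,s)$ and $\square w$ tend to zero at infinity, uniformly in time, then so does $w$.
\end{lemma}
\begin{proof}
As the curvature is bounded, there is a smooth proper function $\rho \geq 0$ with bounded gradient and Hessian for $g(s)$. By Shi's estimates the same holds for all $g(\tau)$, $\tau \in [s,t]$. Hence $|\Delta e^{-\rho}| \leq A e^{-\rho}$ for some $A$. Given $\delta>0$, the maximum principle shows that
\begin{align*}
    |w| \leq \delta (1+\tau-s) + C e^{(A+1)(\tau-s)-\rho}
\end{align*}
if $C=C(\delta)$ is large enough.
\end{proof}

\section{Asymptotically conical expanding Ricci solitons}
\label{SectionExpanders}

We normalize gradient expanding Ricci solitons $(M,g,f)$ by
\begin{align*}
    \Ric + \frac{1}{2} g = \Hess f.
\end{align*}
In the notation of \cite{NW23}, the potential is $-f$ and the soliton constant is $1$.

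\begin{definition}
Let $(N,h)$ be a closed Riemannian manifold. The soliton is \emph{asymptotic to the cone} $\gamma = dr^2+r^2h$ if the complement of a compact subset of $M$ is identified with $(r_0,\infty) \times N$ such that
\begin{align*}
    r^j |\nabla_\gamma^j (g-\gamma)|_\gamma \to 0 \quad \text{as } r \to \infty
\end{align*}
for $j=0,1,2$.
\end{definition}

In this case $g$ is complete with bounded curvature, and
\begin{align}
\label{ScalAtInfinity}
    r^2 R \to R_h - (n-1)(n-2)
\end{align}
uniformly as $r \to \infty$. Moreover, $\Hess f - \frac{1}{2}g$ tends to zero at infinity. Thus $\nabla f$ is complete and $f$ is bounded from below. We add a constant so that $f \geq 0$.

Set $\Delta_f = \Delta + \langle \nabla f, \nabla \, \cdot \, \rangle$. The evolution of the scalar curvature and the identity $\Delta f = R + \frac{n}{2}$ give
\begin{align}
\label{SolitonIdentities}
    \Delta_f R = -R - 2|\Ric|^2, \qquad \Delta_f e^{-f} = - \left( R + \frac{n}{2} \right) e^{-f}.
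\end{align}

The next lemma is a special case of \cite[Theorem 2.3]{BC23}.

\begin{lemma}
\label{ScalNonnegative}
If the asymptotic cone has positive scalar curvature, then $R \geq 0$ on $M$.
\end{lemma}
\begin{proof}
By \eqref{ScalAtInfinity}, $R>0$ outside a compact set. Suppose that $R$ is negative somewhere. From \eqref{SolitonIdentities} we obtain
\begin{align}
\label{ScalInequality}
    \Delta_f R \leq - \frac{2}{n} R \left( R + \frac{n}{2} \right).
\end{align}
At a minimum of $R$ this gives $R \geq -\frac{n}{2}$. The strong maximum principle, applied to $R + \frac{n}{2}$, then shows that $R > -\frac{n}{2}$ everywhere.

Let $-c<0$ be the minimum of $Re^f$. Then $R + ce^{-f}$ is nonnegative and vanishes at some point. At this point, \eqref{SolitonIdentities} and \eqref{ScalInequality} yield
\begin{align*}
    0 \leq \Delta_f \left( R + ce^{-f} \right) \leq \left( 1 - \frac{2}{n} \right) R \left( R + \frac{n}{2} \right) < 0,
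\end{align*}
a contradiction.
\end{proof}

Define diffeomorphisms $\psi_t$ by $\partial_t \psi_t = - \frac{1}{t} \nabla f \circ \psi_t$ and $\psi_1 = \id$. Then $g(t) = t \psi_t^* g$, $t>0$, is a Ricci flow with $g(1)=g$. For every function $w$ on $M$,
\begin{align}
\label{SelfSimilarHeat}
    \square (w \circ \psi_t) = - \frac{1}{t} (\Delta_f w) \circ \psi_t.
\end{align}

\begin{lemma}
\label{CoreIsForgotten}
If the asymptotic cone has positive scalar curvature, then $P_{1,t}(e^{-f}) \leq t^{-n/2}$ for all $t \geq 1$.
\end{lemma}
\begin{proof}
By \eqref{SolitonIdentities}, \eqref{SelfSimilarHeat} and lemma \ref{ScalNonnegative},
\begin{align*}
    \square \left( t^{-n/2} e^{-f \circ \psi_t} \right) = t^{-n/2-1} \left( R e^{-f} \right) \circ \psi_t \geq 0.
\end{align*}
The maximum principle implies $P_{1,t}(e^{-f}) \leq t^{-n/2} e^{-f \circ \psi_t} \leq t^{-n/2}$.
\end{proof}

\section{Extending maps from the link}
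\label{SectionExtension}

\begin{proof}[Proof of Theorem \ref{ExtensionTheorem}]
The assumption on $\varphi$ implies that the cone has positive scalar curvature. Since $N$ is compact, there is $\theta \in (0,1)$ such that
\begin{align*}
    |d\varphi|_h^2 < \theta \left( R_h - (n-1)(n-2) \right).
\end{align*}
Choose a smooth map $u \colon M \to \R^k$ with $u(r,p) = \varphi(p)$ for large $r$. Then $r^2|du|_g^2 \to |d\varphi|_h^2$ uniformly as $r \to \infty$. By \eqref{ScalAtInfinity}, outside a compact set we have both $|du|^2 \leq \theta R$ and $u \in \varphi(N)$. Hence there is $C>0$ such that on all of $M$
\begin{align}
\label{InitialBounds}
    |du|^2 \leq \theta R + Ce^{-f} \quad \text{and} \quad \dist(u, \varphi(N))^2 \leq Ce^{-f}.
\end{align}

Fix $t>1$ and set $\Phi = P_{1,t}u$. For $x \in M$ let $\nu$ be the probability measure which represents $P_{1,t}$ at $x$, so that $\Phi(x) = \int u \, d\nu$. Proposition \ref{HeatEstimates} (b) and (c), lemma \ref{CoreIsForgotten} and \eqref{InitialBounds} give
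\begin{align*}
    \int |u - \Phi(x)|^2 d\nu \leq 2(t-1) \left( \theta \frac{n}{2(t-1)} + Ct^{-n/2} \right) \leq \theta n + 2Ct^{1-n/2}.
\end{align*}
For every $y \in M$ we have $\dist(\Phi(x), \varphi(N)) \leq |u(y) - \Phi(x)| + \dist(u(y),\varphi(N))$. Taking the $L^2(\nu)$-norm in $y$, we find that
\begin{align*}
    \dist(\Phi(x), \varphi(N)) \leq \left( \theta n + 2Ct^{1-n/2} \right)^{1/2} + \left( Ct^{-n/2} \right)^{1/2}.
\end{align*}
The right hand side does not depend on $x$. Since $n \geq 3$ and $\theta<1$, we may choose $t$ so large that it is less than $\sqrt{n}$.

It remains to check the boundary values. For $\tau \in [1,t]$, the map $w = P_{1,\tau}u - u$ vanishes at $\tau = 1$ and satisfies $\square w = \Delta_{g(\tau)}u$. The first and second derivatives of $u$ with respect to $g$ tend to zero at infinity. The metrics $g(\tau)$ are uniformly equivalent to $g$, and their connections differ from that of $g$ by bounded tensors. Therefore $\square w$ tends to zero at infinity, uniformly in $\tau$. Lemma \ref{DecayAtInfinity} shows that $\Phi - u \to 0$ at infinity. Thus $\Phi$ extends continuously to $\overline{M}$ with $\Phi_{|N} = \varphi$.
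\end{proof}

\begin{remark}
\label{Sharpness}
For every $a \in (0,1)$, Bryant \cite{Bry05} constructed an expander on $\R^n$ asymptotic to the cone over $S^{n-1}(a)$. The dilation $\varphi \colon S^{n-1}(a) \to S^{n-1}(\varrho) \subset \R^n$ satisfies the assumption of Theorem \ref{ExtensionTheorem} if $\varrho^2 < (n-2)(1-a^2)$. Every extension of $\varphi$ over the ball takes the value $0$. Hence the theorem is false with any constant smaller than $\sqrt{n-2}$ in place of $\sqrt{n}$.
\end{remark}

\begin{corollary}
\label{SphereValued}
Let $M^n$ be a gradient expanding Ricci soliton asymptotic to the cone over $(N,h)$. Then every smooth map $\varphi$ from $N$ to the unit sphere $S^k$ with
\begin{align}
\label{SphereCondition}
    R_h > (n-1)(n-2) + n |d\varphi|_h^2
\end{align}
extends to a continuous map $\overline{M} \to S^k$.
\end{corollary}
\begin{proof}
Apply Theorem \ref{ExtensionTheorem} to $\sqrt{n} \, \varphi \colon N \to \R^{k+1}$. The extension $\Phi$ has no zeros, so $\Phi/|\Phi|$ is the required map.
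\end{proof}

We will use the following form of the connected sum construction of Gromov-Lawson \cite{GL80b}. If two closed $3$-manifolds satisfy $R>\kappa$ for a constant $\kappa$, then so does their connected sum, for a metric which agrees with the given ones outside arbitrarily small balls.

\begin{corollary}
\label{OrientableConsequences}
\text{}
\begin{enumerate}
    \item Let $\Sigma$ be a closed Riemannian manifold, $d \geq 1$ and $n = d+1+\dim \Sigma$. Suppose that
    \begin{align*}
        R_\Sigma > (n-1)(n-2) + d(n-d+1) b^{-2}.
    \end{align*}
    If $M$ is a gradient expanding Ricci soliton asymptotic to the cone over $S^d(b) \times \Sigma$, then the projection to $S^d$ extends over $\overline{M}$. In particular, $b_d(\overline{M}) \geq 1$ and $\overline{M}$ is not the filling $D^{d+1} \times \Sigma$.
    \item Let $N$ be the connected sum of a closed $3$-manifold $N'$ of positive scalar curvature and $j$ copies of $S^2 \times S^1$. There is a cone of positive scalar curvature over $N$ such that the fundamental group of every gradient expanding Ricci soliton asymptotic to it surjects onto the free group of rank $j$.
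\end{enumerate}
\end{corollary}
\begin{proof}
In (a), the projection $\varphi$ to the unit sphere satisfies $|d\varphi|^2 = db^{-2}$, and the link has scalar curvature $R_\Sigma + d(d-1)b^{-2}$. Thus the assumption is \eqref{SphereCondition}. The extension is a retraction of $\overline{M}$ onto $S^d \times \{ p \}$, which proves the last sentence.

For (b), let $Y \subset \R^{2j}$ be a union of $j$ round circles through the origin which lie in mutually orthogonal planes. If their radii are large, then $Y$ is a retract of its $2$-neighborhood. On the $i$-th copy of $S^2 \times S^1$, let $\varphi$ be the projection to $S^1$ followed by a smooth map of degree one to the $i$-th circle which vanishes on an interval. Set $\varphi=0$ on $N'$. Shrink $N'$ and the $2$-spheres until $R > 6 + \max |d\varphi|^2$ on all summands, and take the connected sums in the regions where $\varphi = 0$. By Theorem \ref{ExtensionTheorem}, the resulting map $\varphi \colon N \to Y$ extends to a map $\overline{M} \to Y$. Since $\varphi$ is surjective on fundamental groups, so is its extension.
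\end{proof}

The orbifolds in the conjecture of Bamler-Chen contain one copy of $S^1 \times D^3$ for each summand $S^2 \times S^1$ of the link. Part (b) shows that these copies cannot in general be traded for $S^2 \times D^2$.

\section{Necks whose cross section does not bound}
\label{SectionNecks}

In this section we prove Theorem \ref{NeckTheorem}. By a regular fiber we mean the preimage of a regular value which is neither the south pole nor the image of a singular point of $M$.

We rescale so that $\lambda = 200n$. Then $|dz|^2 \leq 1$, and we assume for a contradiction that the Ricci flow exists on $[0,\frac{1}{100}]$. Regard $z$ as a map to $\R^{k+1}$, with north pole $e_{k+1}$, and set
\begin{align*}
    Z = P_{0,t} z, \qquad v = 1 - \langle Z, e_{k+1} \rangle \in [0,2].
\end{align*}
Proposition \ref{HeatEstimates} (a) and (b) show that
\begin{align}
\label{BoundsForZ}
    \square v = 0, \qquad |\nabla v| \leq 1, \qquad 1-2t \leq |Z|^2 \leq 1.
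\end{align}
By lemma \ref{DecayAtInfinity}, $Z$ tends to the south pole at infinity, uniformly in time. In particular, $\{ v \leq 1 \}$ is a compact subset of $M \times [0,\frac{1}{100}]$.

The first step is topological. It shows that the neck cannot be forgotten by the heat flow.

\begin{lemma}
\label{NeckPersists}
For every $t \in (0,\frac{1}{100}]$ there is $x \in M$ with $v(x,t) \leq 2t$.
\end{lemma}
\begin{proof}
By \eqref{BoundsForZ}, the map $F = Z/|Z| \colon M \times [0,t] \to S^k$ is well-defined. Preimages of compact subsets of the upper hemisphere are compact. We claim that $F(\cdot,t)$ takes the value $e_{k+1}$.

If not, then $F(\cdot,t)$ omits a neighborhood $U$ of $e_{k+1}$ in the upper hemisphere. The singular points of $M$ trace out finitely many smooth curves in $S^k$, and these have measure zero because $k \geq 2$. By Sard's theorem there is $q \in U$ which lies on none of these curves and is a regular value of both $F$ and $z$. Then $F^{-1}(q)$ is a compact manifold with boundary $z^{-1}(q) \times \{ 0 \}$. This contradicts the assumption on $z$.

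At a point with $F(x,t) = e_{k+1}$ we have $v = 1-|Z| \leq 1-|Z|^2 \leq 2t$.
\end{proof}

The second step is a variant of Chen's local lower bound for the scalar curvature \cite{Che09}, with $v$ in the role of the distance function.

\begin{lemma}
\label{LocalLowerBound}
On $\{ v<1 \}$ we have $R > -4n(1-v)^{-2}$.
\end{lemma}
\begin{proof}
Set $\eta = (1-v)^{-2}$. By \eqref{BoundsForZ}, $\square \eta = -6\eta^2 |\nabla v|^2 \geq -6\eta^2$. The function $R+4n\eta$ is positive on $\{ v<1 \}$ at $t=0$, and it tends to infinity as $v \to 1$. If it has a zero, then by compactness of $\{ v \leq 1 \}$ it has a first one. There \eqref{ScalEvolution} gives
\begin{align*}
    0 \geq \square (R+4n\eta) \geq \frac{2}{n}(4n\eta)^2 - 24n\eta^2 = 8n\eta^2,
\end{align*}
which is absurd.
\end{proof}

\begin{proof}[Proof of Theorem \ref{NeckTheorem}]
Set
\begin{align*}
    D = \frac{1}{200} + \frac{v}{4} - t.
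\end{align*}
Then $D>0$ at $t=0$. By lemma \ref{NeckPersists}, $D \leq 0$ at some point at time $\frac{1}{100}$. Since $D>0$ on $\{ v \geq \frac{1}{2} \}$, there is a first time $t_* \leq \frac{1}{100}$ at which $D$ has a zero $x_*$, and $v(x_*,t_*) < \frac{1}{2}$.

For $t<t_*$ define
\begin{align*}
    H = \frac{n}{D}, \qquad K = \frac{n}{\frac{1}{25} - 2t}, \qquad B = H-K.
\end{align*}
Note that $25n \leq K \leq 50n$ and $K' = \frac{2}{n}K^2$. Since $H$ is a convex function of $v$ and $\square v = 0$, we have $\square H \leq \frac{1}{n}H^2$. As $H^2 \leq 2B^2+2K^2$, it follows that
\begin{align}
\label{Subsolution}
    \square B \leq \frac{1}{n} H^2 - \frac{2}{n} K^2 \leq \frac{2}{n} B^2.
\end{align}

We compare $R$ and $B$ on the set $\{ v \leq \frac{1}{2} \}$. At $t=0$ this set lies over the upper hemisphere, so that $B \leq H \leq 200n \leq R$. Where $v = \frac{1}{2}$ we have $D \geq \frac{3}{25}$, and lemma \ref{LocalLowerBound} gives
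\begin{align*}
    B \leq \frac{25}{3} n - 25n < -16n < R.
\end{align*}
By \eqref{ScalEvolution} and \eqref{Subsolution}, $\square (R-B) \geq \frac{2}{n}(R+B)(R-B)$. For each $t'<t_*$, the maximum principle on the compact set $\{ v \leq \frac{1}{2}, \ t \leq t' \}$ thus shows that $R \geq B$. However, $B(x_*,t) \to \infty$ as $t \to t_*$, while $R$ is bounded. This is the desired contradiction.
\end{proof}

\begin{remark}
The assumption on the fibers cannot be dropped. The product of the three-dimensional steady Bryant soliton with a line contains arbitrarily long necks modelled on $S^2 \times \R^2$, and its Ricci flow exists for all time. In contrast, Theorem \ref{NeckTheorem} shows that no immortal Ricci flow contains a sufficiently long and precise neck modelled on $\RP^2 \times \R^2$.
\end{remark}

\section{Cones without expanding Ricci solitons}
\label{SectionProofMainTheorem}

\begin{definition}
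\label{DefFlowOutOfCone}
Let $\gamma = dr^2+r^2h$ be the cone over $(N,h)$. A Ricci flow $(M,g(t))$, $t \in (0,T)$, \emph{comes out of a conical singularity modelled on $\gamma$} if an open subset of the regular part of $M$ is identified with $(0,r_0) \times N$ such that the following holds. As $t \to 0$, the metrics $g(t)$ converge on this set in $C^2_{\mathrm{loc}}$ to a metric $g_0$, and
\begin{align*}
    r^j |\nabla_\gamma^j (g_0-\gamma)|_\gamma \to 0 \quad \text{as } r \to 0
\end{align*}
for $j=0,1,2$. If $g_0=\gamma$, we say that the flow comes out of $\gamma$.
\end{definition}

This includes flows on closed manifolds which start from a space with isolated conical singularities, as in \cite{GS18}.

\begin{proposition}
\label{Obstruction}
Let $(N^{n-1},h)$ be closed and let $\varphi \colon N \to S^k$, $k \geq 1$, be a smooth map whose regular fibers are not null-cobordant.
\begin{enumerate}
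    \item If $R_h > (n-1)(n-2) + n|d\varphi|_h^2$, then no gradient expanding Ricci soliton is asymptotic to the cone over $(N,h)$.
    \item There is $\Lambda = \Lambda(n)$ such that if $R_h > \Lambda \left( 1 + \max |d\varphi|_h^2 \right)$, then no Ricci flow comes out of a conical singularity modelled on the cone over $(N,h)$.
\end{enumerate}
\end{proposition}
\begin{proof}
Suppose that $M$ is a soliton as in (a). By corollary \ref{SphereValued}, $\varphi$ extends to a map $\overline{M} \to S^k$. After a homotopy relative to $N$, the extension is smooth, and constant near each singular point. Choose a regular value of both $\varphi$ and its extension which is not the image of a singular point. Its preimage is a compact manifold whose boundary is a regular fiber of $\varphi$, a contradiction.

For (b), note that $k \leq n-1$ since the regular fibers are nonempty. Fix a smooth map
\begin{align*}
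    \pi \colon (0,\infty) \times S^k \to S^{k+1}
\end{align*}
which sends an open ball with closure in $(1,2) \times S^k$ diffeomorphically onto the complement of the south pole, and sends everything else to the south pole. Suppose that $(M,g(t))$, $t \in (0,T)$, is a Ricci flow as in definition \ref{DefFlowOutOfCone}. For $\varrho < r_0/2$ define
\begin{align*}
    z(r,p) = \pi \left( r/\varrho, \varphi(p) \right)
\end{align*}
on the annulus $A = [\varrho,2\varrho] \times N$, and extend $z$ to $M$ by the south pole. The regular fibers of $z$ are diffeomorphic to regular fibers of $\varphi$, so they are not null-cobordant.

Set $m = 1 + \max |d\varphi|_h^2$. There is $C = C(n)$ such that $|dz|_\gamma^2 \leq Cm\varrho^{-2}$ on $A$. Choose $\Lambda \geq \max \{ 2(n-1)(n-2), \, 6400nC \}$ and set $\lambda = \frac{\Lambda m}{16\varrho^2}$. Then on $A$ we have
\begin{align*}
    R_\gamma \geq \frac{\Lambda m}{8\varrho^2} = 2\lambda \quad \text{and} \quad |dz|_\gamma^2 \leq \frac{\lambda}{400n}.
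\end{align*}
If $\varrho$ is small, and $s>0$ is small depending on $\varrho$, then $g(s)$ and $z$ therefore satisfy the assumptions of Theorem \ref{NeckTheorem}. Hence $T \leq s + 2n/\lambda$. Letting first $s \to 0$ and then $\varrho \to 0$, we obtain $T=0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{MainTheorem}]
The manifolds $\RP^2$ and $\CP^2$ have odd Euler characteristic, so they are not null-cobordant.

Let $\varphi \colon \RP^2(a) \times S^1(b) \to S^1$ be the projection to the unit circle. Then $R_h = 2a^{-2}$ and $|d\varphi|_h^2 = b^{-2}$. For $n=4$, the condition in proposition \ref{Obstruction} (a) reads
\begin{align*}
    2a^{-2} > 6 + 4b^{-2},
\end{align*}
and it implies that the cone has positive scalar curvature. This proves part (a). The condition in proposition \ref{Obstruction} (b) reads $2a^{-2} > \Lambda(1+b^{-2})$. It holds if $a < \Lambda^{-1/2} \min \{ 1,b \}$, which proves part (b).

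For part (c), first let $N$ be $\RP^2 \times S^{n-3}$ or $\CP^2 \times S^{n-5}$, and let $\varphi$ be the projection to the unit sphere. Shrinking the standard metric on the first factor makes $R_h$ arbitrarily large and does not change $|d\varphi|_h$. Thus both conditions of proposition \ref{Obstruction} can be satisfied.

Finally, let $N = (\RP^2 \times S^1) \# N'$. On $\RP^2 \times S^1$, let $\varphi$ be the projection to $S^1$ followed by a smooth map $S^1 \to S^1$ of degree one which is constant on an interval. A regular fiber consists of an odd number of copies of $\RP^2$. Given $\kappa$, shrink $\RP^2$ and $N'$ until $R>\kappa$ on both summands. Take the Gromov-Lawson connected sum in the region where $\varphi$ is constant, and extend $\varphi$ by this constant. For large $\kappa$, both conditions of proposition \ref{Obstruction} hold.

In all cases the two conditions are open in the $C^2$-topology on the metrics of $N$, and the first one implies that the cone has positive scalar curvature.
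\end{proof}

\end{document}
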